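\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Q}{\mathcal Q}
\newcommand{\E}{\mathcal E}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Existence of bumpy black holes in six and higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every spacetime dimension $D\ge6$ there are asymptotically flat stationary vacuum black holes with spherical horizon which are not Myers--Perry black holes. They form infinitely many branches bifurcating from the singly spinning Myers--Perry family, as conjectured by Emparan and Myers. We write the vacuum equations in Bianchi gauge as an elliptic variational problem, and choose a boost of the frame along the Killing directions so that its indefinite Hessian has a Morse index. This index is unbounded in the ultraspinning limit. As an application, mass and angular momentum do not determine a vacuum black hole even when its topology and symmetry group are prescribed.
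\end{abstract}
\maketitle

\section{Introduction}

A basic problem of general relativity is to classify the asymptotically flat stationary vacuum black holes. In dimension $D=4$ the regular analytic ones belong to the Kerr family (cf.\ \cite{CC}, \cite{HLZ}), and in every dimension the static ones with non-degenerate horizon are Schwarzschild \cite{GIS}. For $D=5$ uniqueness fails because of the black ring \cite{ER}. It is restored if one fixes the topology and assumes two axial symmetries: with a spherical horizon and the simplest exterior, only the Myers--Perry solutions remain (cf.\ \cite{MI}, \cite{HY}).

Let $D\ge6$ and $k=D-4\geq 2$. Up to scaling, the Myers--Perry metric \cite{MP} rotating in one plane is
\begin{equation}\label{MP}
g_a=-(e^0)^2+(e^1)^2+(e^r)^2+(e^\theta)^2+r^2\cos^2\theta\,g_{S^k},
\end{equation}
where
\begin{equation}\label{frame}
\begin{split}
&e^0=\sqrt{P/\Sigma}\,(dt-a\sin^2\theta\,d\varphi),\qquad e^1=\frac{\sin\theta}{\sqrt\Sigma}\,(U\,d\varphi-a\,dt),\\
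&e^r=\sqrt{\Sigma/P}\,dr,\qquad e^\theta=\sqrt\Sigma\,d\theta,\\
&U=r^2+a^2,\quad \Sigma=r^2+a^2\cos^2\theta,\quad P=U-m,\quad m=(1+a^2)r^{1-k}.
\end{split}
\end{equation}
It is defined on $V=\R\times\{r>1\}\times S^{D-2}$, with $\theta\in[0,\pi/2]$, and it is invariant under $G=\R\times U(1)\times O(k+1)$. The horizon $r=1$ is generated by $\partial_t+\Omega\partial_\varphi$ and has surface gravity $\kappa$, where
\begin{equation}\label{kO}
\Omega=\frac a{1+a^2},\qquad \kappa=\frac{k+1+(k-1)a^2}{2(1+a^2)}.
\end{equation}
In contrast to dimensions four and five, $g_a$ has a regular horizon for every $a$, and the angular momentum is unbounded at fixed mass.

Emparan and Myers \cite{EM} observed that for large $a$ the horizon is a thin pancake, which near the axis resembles a black membrane. Since membranes have static Gregory--Laflamme modes \cite{GL}, they conjectured that new black holes with rippled spherical horizons branch off the family $g_a$. An infinite sequence of such branches is a central part of the phase diagram proposed in \cite{EHNOR}. These solutions are now called \emph{bumpy} black holes. The question is the following:
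\begin{equation}\label{question}
\textit{Do new stationary vacuum black holes bifurcate from the family } g_a\textit{?}
\end{equation}
We prove that they do, in every dimension $D\geq6$.

We call a $G$-invariant vacuum metric $g$ on $V$ a \emph{regular black hole} if it has the following properties.
\begin{enumerate}
\item[(i)] In Cartesian coordinates at infinity, $g$ differs from the Minkowski metric by $O(r^{-\nu})$ for some $\nu>\frac{D-3}2$, with corresponding decay of all derivatives.
\item[(ii)] The level sets of $t$ are Cauchy surfaces of $V$, and every point of $V$ lies both in the past and in the future of the asymptotic region.
\item[(iii)] The metric extends, as a real analytic vacuum metric, across a bifurcate Killing horizon attached at $r=1$, with bifurcation surface $S^{D-2}$.
\end{enumerate}

\begin{theorem}\label{main}
Let $D\ge6$. There is a sequence $a_j\to\infty$ and, for each $j$, a real analytic curve $g(s)$, $s\in[0,1)$, of regular black holes with $g(0)=g_{a_j}$, such that for $s>0$ the metric $g(s)$ is not isometric to the exterior of any Myers--Perry black hole.
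\end{theorem}

The curve is analytic in the weighted H\"older space introduced in \S2. Theorem \ref{main} shows that the five-dimensional uniqueness theorem for spherical horizons has no analogue in higher dimensions.

\begin{theorem}\label{nonunique}
For every $D\ge6$ there are pairs of non-isometric regular black holes with the same mass $M$ and the same angular momenta. Both have exterior $V$, horizon $S^{D-2}$ and symmetry $G$. The ratio $|J|^{D-3}/M^{D-2}$ can be taken arbitrarily large.
\end{theorem}

Our gauge fixing follows the work of An \cite{An} on the Bartnik boundary data. There the stationary vacuum equations are made elliptic by a Bianchi gauge relative to a stationary reference metric, and the gauge is recovered afterwards from an invertible operator on vector fields. Her boundary value problem is one unknown short as long as the frame of the Lorentzian plane normal to the boundary is tied to the slicing. She closes it by letting the boost angle of that frame be a free function. There is a similar freedom in the Lorentzian plane spanned by $\partial_t$ and $\partial_\varphi$, which we use to gain a sign.

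In \S3 we gauge the equations so that they remain variational. The Hessian has infinitely many positive and infinitely many negative directions. It is therefore not enough to exhibit many negative test tensors: one must also know that no directions move the other way. Each choice of boost singles out a class of ``twist'' deformations. We show in \S4 that for a suitable boost the Hessian is negative definite on this class, for every $a$. This is the main estimate of the paper. In \S5 we use it to define a finite Morse index, and prove that the index tends to infinity with $a$. In \S6 we show that the jumps of the index produce new solutions. Explicit calculations are collected in \S7.

The previous evidence for \eqref{question} is numerical or formal. Stationary zero modes were found numerically in \cite{D1}, \cite{D2}, nonlinear solutions were computed in dimensions six and seven in \cite{DSW}, \cite{EFM}, and the expansion in $1/D$ was studied in \cite{ST}. To our knowledge no existence proof has been given in any dimension. The closest rigorous works we know are \cite{Co}, on the Gregory--Laflamme mode of the black string, and \cite{CS}, on bifurcation from Kerr in the presence of a scalar field. Our treatment of the horizon follows \cite{AKW}, and the use of a changing Morse index to detect bifurcation is classical (cf.\ \cite{MW}, \cite{SW}). The result is local: we do not locate the $a_j$, nor follow the branches to their conjectured mergers with black rings.

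\section{Background}

All operators refer to $g_a$ unless we say otherwise. We write $\delta=-\dv$, $\delta^*\xi=\frac12L_\xi g_a$, $\overline h=h-\frac12(\tr h)g_a$, and $\beta h=\delta\overline h$ for the Bianchi operator. Let $L_a=\nabla^*\nabla-2\mathring R$ be the Lichnerowicz operator. Since $g_a$ is Ricci flat, one has (cf.\ \cite{Be})
\begin{equation}\label{ids}
2\Ric'(h)=L_ah-2\delta^*\beta h,\qquad \beta L_a=\nabla^*\nabla\beta,\qquad 2\beta\delta^*=\nabla^*\nabla=d\delta+\delta d .
\end{equation}

A tensor field on $V$ is called \emph{admissible} if it is invariant under $G$ and under $(t,\varphi)\mapsto(-t,-\varphi)$. Let $\Oc=\{r>1,\ 0<\theta<\pi/2\}$ be the space of principal orbits, and let $(y^A)=(t,\varphi)$. An admissible metric has the block form
\begin{equation}\label{block}
g=\mathsf G_{AB}\,dy^Ady^B+g_\Oc+\ell^2g_{S^k},
\end{equation}
with coefficients defined on $\Oc$. An admissible 1-form is a combination of $dr$ and $d\theta$.

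The field $\partial_t$ is spacelike in the ergoregion, and the coordinates degenerate at the horizon. Both difficulties are removed by the substitution
\begin{equation}\label{wick}
t=-i\tau/\kappa,\qquad \varphi=\phi+\Omega t .
\end{equation}
Let $\X=\R^2\times S^{D-2}$, where $(\sqrt{r-1},\tau)$ are polar coordinates on $\R^2$ and $\phi$ replaces $\varphi$ on the sphere. Then \eqref{wick} turns an admissible tensor into a complex tensor on $\X\setminus\{r=1\}$, invariant under $U(1)^2\times O(k+1)$. It is a constant linear change of coordinates on which no component depends, so it commutes with all natural differential operators.

To compare different values of $a$, fix on $\X$ the Riemannian Schwarzschild metric $\hat g$ obtained from $g_0$. Its coframe is
\begin{equation*}
\hat e^0=\frac{\sqrt F}{\kappa_0}\,d\tau,\quad \hat e^1=r\sin\theta\,d\phi,\quad \hat e^r=\frac{dr}{\sqrt F},\quad \hat e^\theta=r\,d\theta,
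\end{equation*}
where $F=1-r^{-1-k}$ and $\kappa_0=\frac{k+1}2$. Let $\Psi_a$ map $(\hat e^0,\hat e^1,\hat e^r,\hat e^\theta)$ to $(ie^0,e^1,e^r,e^\theta)$ and act as the identity on $T^*S^k$.

\begin{lemma}\label{Psi}
$\Psi_a$ extends to an automorphism of $T^*\X\otimes\mathbb C$, real analytic on $\X$ and in $a\in\R$.
\end{lemma}

The verification is in \S7.1. In particular $g_a=\Psi_a\hat g$ is a non-degenerate analytic complex metric on all of $\X$. For an admissible $h$ put $\hat h=\Psi_a^{-1}h$. The component $\hat h_{01}$ is imaginary, and all the others are real.

Fix $\alpha\in(0,1)$. Let $S^{j,\alpha}_\nu$ be the real Banach space of admissible symmetric 2-tensors $h$ such that $\hat h\in C^{j,\alpha}_{loc}(\X)$, and such that the Cartesian components of $\hat h$ in the end $\R^{D-1}$ have finite weighted H\"older norm with decay $r^{-\nu}$. Define $T^{j,\alpha}_\nu$ likewise for 1-forms. We identify these spaces for different $a$ by means of $\hat h$. In the Cartesian coordinates $(\sqrt Ue^{i\varphi}\sin\theta,\ r\cos\theta\,\omega)$, $\omega\in S^k$, the metric $g_a$ is Minkowski up to $O(r^{3-D})$, and the norms are equivalent to the usual weighted norms of the components of $h$. Unless stated otherwise,
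\begin{equation*}
\tfrac{D-3}2<\nu<D-3 .
\end{equation*}

Integrals are taken over $\Oc$ with the measure
\begin{equation*}
d\mu=\Sigma\,\sin\theta\,(r\cos\theta)^k\,dr\,d\theta ,
\end{equation*}
and we put $(h,h')_a=\int\langle h,h'\rangle_{g_a}d\mu$. Up to a constant this is integration over $\X$ with the volume form of $g_a$. Hence integration by parts produces boundary terms only at infinity. For two fields decaying at the rate $\nu$ these terms vanish, since $2\nu+1>D-2$.

\begin{proposition}\label{ell}
On admissible tensors, $L_a$ agrees with an equivariant elliptic operator $\tilde L_a$ on $\X$ with analytic coefficients, whose principal part is that of the Laplacian of a Riemannian metric $\gamma_a$. For $0<\nu<D-3$ the map $L_a:S^{2,\alpha}_\nu\to S^{0,\alpha}_{\nu+2}$ is Fredholm of index zero, and its kernel is independent of $\nu$. The same statements hold for $\nabla^*\nabla$ on admissible 1-forms.
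\end{proposition}

\begin{proof}
By \eqref{wick},
\begin{equation*}
\begin{split}
\Sigma\,g_a^{-1}={}&-\frac1P\big(i\kappa U\partial_\tau+(a-U\Omega)\partial_\phi\big)^2+P\partial_r^2+\partial_\theta^2+\frac{\Sigma}{r^2\cos^2\theta}\,g_{S^k}^{-1}\\
&+\frac1{\sin^2\theta}\big((1-a\Omega\sin^2\theta)\partial_\phi+i\kappa a\sin^2\theta\,\partial_\tau\big)^2 .
\end{split}
\end{equation*}
Define a Riemannian metric on $\X$ by
\begin{equation*}
\Sigma\,\gamma_a^{-1}=\frac{\kappa^2U^2}P\partial_\tau^2+P\partial_r^2+\partial_\theta^2+\frac{\partial_\phi^2}{\sin^2\theta}+\frac{\Sigma}{r^2\cos^2\theta}\,g_{S^k}^{-1}.
\end{equation*}
It is regular at $r=1$ because $P'(1)=2\kappa U(1)$. Since $(a-U\Omega)/P$ is analytic, $g_a^{-1}-\gamma_a^{-1}$ is a combination of products of $\partial_\tau$ and $\partial_\phi$ with analytic invariant coefficients. We obtain $\tilde L_a$ by adding to $L_a$ the corresponding combination of products of the Lie derivatives $L_{\partial_\tau}$, $L_{\partial_\phi}$, which annihilate admissible tensors.

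In the end, $L_a$ acts on the Cartesian components of an invariant $\hat h$ as
\begin{equation}\label{end}
-\Delta_{\R^{D-1}}+O(r^{-1})\partial^2+O(r^{-2})\partial+O(r^{-3}).
\end{equation}
The standard weighted theory (cf.\ \cite{Ba}, \cite{LM}) now gives the Fredholm property and the independence of the kernel. It applies to every operator on the segment from $\Psi_a^{-1}\tilde L_a\Psi_a$ to the connection Laplacian of $\hat g$, acting on complex invariant tensors. The last operator is an isomorphism by the maximum principle, so the index is zero. The complex invariant tensors are the complexification of the admissible ones, so the real index is zero as well. The proof for 1-forms is the same.
\end{proof}

\section{The gauged variational problem}

We begin with the operator that controls the gauge. For stationary metrics that are not static its invertibility is not automatic (cf.\ \cite[Remark 4.3]{An}). Here it follows from the reflection symmetry, as in \cite{FW}.

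\begin{lemma}\label{vector}
The map $\nabla^*\nabla:T^{2,\alpha}_\nu\to T^{0,\alpha}_{\nu+2}$ is an isomorphism.
\end{lemma}

\begin{proof}
If $\nabla^*\nabla\xi=0$, then \eqref{ids} gives $\int(|d\xi|^2+|\delta\xi|^2)d\mu=0$. Both terms are non-negative, because $d\xi$ is a multiple of $dr\wedge d\theta$. Since $\X$ is simply connected, $\xi=du$ for an invariant harmonic function $u$, which has a limit at infinity because $\nu>1$. By the maximum principle $u$ is constant. Proposition \ref{ell} completes the proof.
\end{proof}

\begin{lemma}\label{gauge}
Let $h\in\ker L_a$. Then $\beta h=0$ and $\Ric'(h)=0$. If moreover $h=L_Yg_a$ over $\Oc$ for some smooth vector field $Y$ on $\Oc$, then $h=0$.
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{ids} and Lemma \ref{vector}. For the second, lift $Y$ to the union of the principal orbits in $\X$. There it satisfies the prolonged Killing equation
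\begin{equation*}
\nabla\nabla Y=Rm*Y+\nabla h ,
\end{equation*}
where $\nabla h$ stands for a linear combination of components. Along curves this is a linear ODE for $(Y,\nabla Y)$ with coefficients smooth on $\X$. The omitted set is a finite union of submanifolds of codimension at least two. So $(Y,\nabla Y)$ is locally bounded and Lipschitz, and $Y$ extends smoothly to $\X$.

In the end the equation gives
\begin{equation*}
|\partial^2Y|\le C\big(r^{-1-\nu}+r^{2-D}|\partial Y|+r^{1-D}|Y|\big).
\end{equation*}
By Gronwall's inequality $\partial Y$ is bounded and converges to a constant matrix. This matrix is skew because $h\to0$, and it commutes with $O(2)\times O(k+1)$, so it is zero. Integrating from infinity gives $\partial Y=O(r^{-\nu})$. Hence $Y$ tends to a constant vector, which also vanishes by symmetry, and $Y=O(r^{1-\nu})$. Finally $\nabla^*\nabla Y=\beta h=0$, so $Y=0$ by Proposition \ref{ell} and Lemma \ref{vector}.
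\end{proof}

For small $h\in S^{2,\alpha}_\nu$ put $g=g_a+h$. Let $\mathfrak E(g)$ be the contravariant Einstein tensor of $g$, multiplied by $dvol_g/dvol_{g_a}$, with its indices then lowered by $g_a$. The gauged equation is
\begin{equation}\label{eq}
\E_a(h):=\mathfrak E(g_a+h)+\overline{\delta^*\beta h}=0 .
\end{equation}
The map $(a,h)\mapsto\E_a(h)\in S^{0,\alpha}_{\nu+2}$ is real analytic. By \eqref{ids},
\begin{equation*}
\E_a(0)=0,\qquad D\E_a(0)h=\tfrac12\overline{L_ah}.
\end{equation*}

The tensor $\mathfrak E$ is the Euler--Lagrange expression of $-\int R_g\,dvol_g$, and
\begin{equation*}
(\overline{\delta^*\beta h},h')_a=\int\langle\beta h,\beta h'\rangle\,d\mu .
\end{equation*}
Hence $D\E_a(h)$ is symmetric for $(\cdot,\cdot)_a$ at every small $h$. It follows that the analytic function
\begin{equation*}
I_a(h)=\int_0^1\big(\E_a(sh),h\big)_a\,ds
\end{equation*}
satisfies $DI_a(h)h'=(\E_a(h),h')_a$. Its Hessian at $h=0$ is $\frac12\Q_a$, where
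\begin{equation}\label{Q}
\Q_a(h,h')=(L_ah,\overline{h'})_a .
\end{equation}

\begin{theorem}\label{regular}
Let $a$ range over a compact interval. If $\E_a(h)=0$ and $h\in S^{2,\alpha}_\nu$ is sufficiently small, then $\beta h=0$ and $g_a+h$ is a regular black hole. Its surface gravity and angular velocity are given by \eqref{kO}.
\end{theorem}

\begin{proof}
Replace $L_a$ by $\tilde L_a$ in the linear part of \eqref{eq}. This yields a quasilinear system with analytic coefficients, which is elliptic for small $h$. Thus $h$ is real analytic on $\X$ \cite{Mo}, and scaled Schauder estimates in the end give (i).

Let $\xi=\beta h$, and let $C$ be the difference of the connections of $g$ and $g_a$. The Bianchi identity for $g$ reads $\nabla_\mu\mathfrak E^{\mu\lambda}+C^\lambda_{\mu\sigma}\mathfrak E^{\mu\sigma}=0$. Inserting $\mathfrak E=-\overline{\delta^*\xi}$ gives $\nabla^*\nabla\xi=C*\nabla\xi$. By Lemma \ref{vector},
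\begin{equation*}
\|\xi\|_{T^{2,\alpha}_\nu}\le c\,\|h\|_{S^{2,\alpha}_\nu}\|\xi\|_{T^{2,\alpha}_\nu}.
\end{equation*}
So $\xi=0$, and $g$ is vacuum.

For (ii), note that $h$ is uniformly small in the frame \eqref{frame}, and that
\begin{equation*}
dt=\frac U{\sqrt{P\Sigma}}\Big(e^0+\frac{a\sin\theta\sqrt P}U\,e^1\Big),\qquad \frac{|a|\sin\theta\sqrt P}U\le\frac{|a|}{\sqrt{1+a^2}}<1 .
\end{equation*}
Hence $dt$ is uniformly timelike for $g$, and causal curves satisfy $|dr/dt|\le cP/\Sigma$. They reach neither $r=1$ nor $r=\infty$ in finite time, so the level sets of $t$ are Cauchy surfaces. In the dual frame the vectors $e_0\pm\frac12e_r$ are timelike, and their integral curves join every point to the asymptotic region in both time directions.

For (iii), let $X_1+iX_2=\sqrt{r-1}\,e^{i\tau}$. The metric extends holomorphically to small complex values of $(X_1,X_2)$. Restrict it to $X_2=iX_0$ with $X_0,X_1$ real. On the wedge $X_1>|X_0|$ this is the Lorentzian metric $g$, with
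\begin{equation*}
(X_1,X_0)=\sqrt{r-1}\,(\cosh\kappa t,\ \sinh\kappa t).
\end{equation*}
By analyticity the restriction is real, vacuum and boost invariant near $X_0=X_1=0$. The boosts spread it to a neighborhood of $\{X_0^2=X_1^2\}$. This set is a bifurcate Killing horizon of $\kappa(X_1\partial_{X_0}+X_0\partial_{X_1})=\partial_t+\Omega\partial_\varphi$.
\end{proof}

\section{Boosted frames and twist deformations}

Let $e^A=e^A_B\,dy^B$, $A=0,1$, be for the moment any invariant orthonormal coframe of the plane spanned by $\partial_t,\partial_\varphi$. Define 1-forms $M^A_B$ on $\Oc$ by the matrix equation $M=de\cdot e^{-1}$, and put
\begin{equation}\label{pqA}
p=M^1_1-M^0_0,\qquad q=M^1_0-M^0_1,\qquad A=M^1_0+M^0_1 .
\end{equation}
If the frame is boosted through an angle $\vartheta(r,\theta)$, then $(p,q)$ undergoes a hyperbolic rotation through $2\vartheta$, and $A$ becomes $A+2d\vartheta$. This is the same type of transformation law as that of the Bartnik data in \cite[\S2]{An}.

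A \emph{twist deformation} is a tensor $\psi\,e^0\odot e^1$, where $\psi$ is a function on $\Oc$ and $e^0\odot e^1=e^0\otimes e^1+e^1\otimes e^0$. Its square norm is $-2\psi^2$. The class of twist deformations depends on the boost.

\begin{lemma}\label{twist}
If $\psi\in C_c^\infty(\Oc)$ and $h=\psi\,e^0\odot e^1$, then
\begin{equation*}
\Q_a(h,h)=-2\int\big(|d\psi|^2+W\psi^2\big)\,d\mu,\qquad W=|p|^2-|q|^2-|A|^2 .
\end{equation*}
\end{lemma}

We refer to \S7.2 for the proof. The quantity $|p|^2-|q|^2$ does not depend on the frame, so the boost enters only through the term $-|A|^2$. The angle $\vartheta$ is therefore a free function which can be used to improve the sign. From now on we use the coframe \eqref{frame}. It is boosted relative to the slices $\{t=\mathrm{const}\}$, and for large $a$ it is approximately the rest frame of the rotating pancake.

\begin{proposition}\label{hardy}
Let $D\ge6$ and $a\in\R$. For the coframe \eqref{frame} and every $\psi\in C^\infty_c(\Oc)$,
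\begin{equation*}
\int\big(|d\psi|^2+W\psi^2\big)\,d\mu\ \ge\ \int\frac{\cot^2\theta+k-1}{\Sigma}\,\psi^2\,d\mu .
\end{equation*}
\end{proposition}

\begin{proof}
Let $\Box$ be the wave operator of $g_a$. For any positive function $\psi_0$ on $\Oc$, integration by parts gives
\begin{equation*}
\int\big(|d\psi|^2+W\psi^2\big)d\mu=\int\psi_0^2\,|d(\psi/\psi_0)|^2d\mu+\int\Big(W-\frac{\Box\psi_0}{\psi_0}\Big)\psi^2d\mu .
\end{equation*}
We take
\begin{equation*}
\psi_0=\frac{\sqrt P}{U\,\Sigma}.
\end{equation*}
With $x=a\cos\theta$ and $\Theta=a^2\sin^2\theta$, the calculation in \S7.3 shows that
\begin{equation}\label{T}
\begin{split}
\Sigma\Big(W-\frac{\Box\psi_0}{\psi_0}\Big)={}&\cot^2\theta+k-1+2(k-2)\frac{P+\Theta}\Sigma\\
&+m\Big[\frac{2(k-3)}U+\frac{2(k-2)}\Sigma+\frac{8r^2}{U^2}+\frac{8r^2}{U\Sigma}+\frac{4x^2}{\Sigma^2}\Big].
\end{split}
\end{equation}
Since $r^2+x^2=\Sigma\le U$, the last two terms in the bracket add up to at least $4/U$. For $k\ge2$ the bracket is thus at least $2(k-1)/U>0$, and the proposition follows.
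\end{proof}

\section{The Morse index}

\subsection{Definition of the index}

Let $\Hc$ be the completion of the admissible symmetric tensors which are smooth and compactly supported on $\X$, in the Hermitian norm $\|\hat\nabla\hat h\|_{L^2(\X,\hat g)}$. By Hardy's inequality this norm controls $\|\hat h/r\|_{L^2}$. Also $S^{2,\alpha}_\nu\subset\Hc$. The singular orbits have codimension at least two, so logarithmic cutoffs show that tensors supported in compact subsets of $\Oc$ are dense in $\Hc$.

Decompose
\begin{equation*}
\Hc=\Hc_+\oplus\Hc_-.
\end{equation*}
Here $\Hc_+$ consists of the trace-free tensors with $h_{01}=0$, and $\Hc_-$ consists of the tensors $\psi\,e^0\odot e^1+\sigma g_a$. In terms of $\hat h$, the three pieces are separated by the trace and by the reflection $\tau\mapsto-\tau$. So the decomposition is topological and independent of $a$.

\begin{proposition}\label{reduced}
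The form $\Q_a$ is bounded on $\Hc$ and continuous in $a$, and $-\Q_a$ is coercive on $\Hc_-$. The reduced form
\begin{equation*}
\mathcal S_a(h)=\max_{h'\in\Hc_-}\Q_a(h+h',h+h'),\qquad h\in\Hc_+,
\end{equation*}
is the sum of a coercive form and a compact form. Projection to $\Hc_+$ maps $\ker L_a$ isomorphically onto $\ker\mathcal S_a$.
\end{proposition}

\begin{proof}
By Proposition \ref{ell} and integration by parts, $\Q_a(h,h')$ is the sum of
\begin{equation}\label{principal}
\int\gamma_a^{\mu\lambda}\,\big\langle\hat\nabla_\mu\hat h,\hat\nabla_\lambda\widehat{\overline{h'}}\big\rangle_{\hat g}\,d\mu
\end{equation}
and of lower order terms; the inner product here is complex bilinear. By \eqref{end} the coefficients of the lower order terms decay one order faster than Hardy's inequality requires. These terms are therefore compact, by Rellich's theorem.

The three pieces of $\Hc$ are orthogonal for \eqref{principal}. This form is coercive on $\Hc_+$, where $\hat h$ is real and trace-free. Its negative is coercive on the twist deformations, where $\hat h$ is imaginary, and on the multiples of $g_a$, since $\overline{g_a}=(1-\frac D2)g_a$.

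Now $L_a(\sigma g_a)=-(\Box\sigma)g_a$. So $\sigma g_a$ is $\Q_a$-orthogonal to all trace-free tensors, and
\begin{equation*}
\Q_a(\sigma g_a,\sigma g_a)=-\tfrac12D(D-2)\int|d\sigma|^2d\mu .
\end{equation*}
By Lemma \ref{twist}, Proposition \ref{hardy} and density, every twist deformation in $\Hc$ satisfies
\begin{equation}\label{neg}
-\Q_a(\psi\,e^0\odot e^1,\psi\,e^0\odot e^1)\ge2\int\frac{\cot^2\theta+k-1}\Sigma\,\psi^2\,d\mu .
\end{equation}
Thus on $\Hc_-$ the form $-\Q_a$ is strictly positive, and is a compact perturbation of a coercive form. Hence it is coercive. The cross terms between $\Hc_+$ and $\Hc_-$ are compact, which gives the assertion about $\mathcal S_a$.

Finally, $\ker\mathcal S_a$ is the isomorphic image of the null space of $\Q_a$. An element of that null space solves $\tilde L_ah=0$ weakly. It is therefore smooth and $O(r^{-(D-3)/2})$, and it lies in $\ker L_a$ by Proposition \ref{ell}. The converse is clear.
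\end{proof}

We define the \emph{Morse index} $i(a)=\ind\mathcal S_a<\infty$ to be the maximal dimension of a subspace on which $\mathcal S_a$ is negative definite. We call $a$ \emph{degenerate} if $\ker L_a\ne0$. The index is locally constant away from the degenerate values.

\subsection{The Schwarzschild metric}

The next result is a form of linearized static uniqueness (cf.\ \cite{Ko}). We give a proof based on the conformal change of \cite{AM}.

\begin{proposition}\label{schw}
The value $a=0$ is not degenerate.
\end{proposition}

\begin{proof}
The reflection $t\mapsto-t$ preserves $g_0$. So the twist part of an element of $\ker L_0$ is itself in the kernel, and it vanishes by \eqref{neg}. Let then $h\in\ker L_0$ be static. By Lemma \ref{gauge}, $\Ric'(h)=0$.

Put $n=D-3$. For a static metric $-N^2dt^2+b$ set
\begin{equation*}
z=\tfrac2n\operatorname{artanh}N,\qquad \check b=(1-N^2)^{2/n}\,b .
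\end{equation*}
In terms of $\check b$ the vacuum equations are (cf.\ \cite{AM})
\begin{equation}\label{cyl}
\Delta z=0,\qquad \Ric=n\coth(nz)\,\nabla^2z+n\big(|dz|^2\,\check b-dz^2\big).
\end{equation}
For $g_0$ the metric $\check b$ is the half cylinder $dz^2+g_{S^{n+1}}$, $z>0$, and $e^z$ is comparable to $r$. The variations of $z$ and $\check b$ in the direction $h$ are smooth up to $z=0$. Since $h=O(r^{-\nu})$ for every $\nu<n$, they and their derivatives are $O(e^{\eta z})$ for every $\eta>0$. Let $w$ and $\chi$ be the variations of $|dz|^2$ and $\nabla^2z$. Both are gauge invariant, because $|dz|^2=1$ and $\nabla^2z=0$ on the cylinder.

\emph{Step 1: $w=0$.} Bochner's formula and \eqref{cyl} give
\begin{equation*}
\Delta|dz|^2-n\coth(nz)\langle d|dz|^2,dz\rangle=2|\nabla^2z|^2 .
\end{equation*}
Hence $\Delta w-n\coth(nz)\partial_zw=0$. Every static metric that is smooth on $\X$ has $|dN|_b=\kappa_0$ on the horizon, so $w=0$ at $z=0$. The function $\cosh(nz)$ solves the same equation and dominates $w$ at infinity. The maximum principle gives $w=0$.

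\emph{Step 2: $\chi=0$.} On $\{z>0\}$, subtract from $h$ the Lie derivative along an invariant vector field, so that the variation of $z$ and the mixed components of the variation of $\check b$ vanish. This requires only an integration in $z$. As $w=0$, the variation of $\check b$ is then a family $\zeta(z)$ of symmetric tensors on $S^{n+1}$, and $\chi=\frac12\partial_z\zeta$.

The first equation in \eqref{cyl} gives $\tr\chi=0$. The mixed components of the second give $\dv\chi=0$, and its tangential components give
\begin{equation}\label{tang}
\Ric_{S^{n+1}}'(\zeta)-n\zeta=\partial_z\chi+n\coth(nz)\chi .
\end{equation}
On transverse trace-free tensors on the unit sphere, $2(\Ric'-n)=\nabla^*\nabla+2$. Differentiating \eqref{tang} in $z$, we obtain
\begin{equation*}
\partial_z^2\chi+n\coth(nz)\,\partial_z\chi=\Big(\nabla^*\nabla+2+\frac{n^2}{\sinh^2(nz)}\Big)\chi .
\end{equation*}
So $|\chi|$ is a subsolution of $\partial_z^2+n\coth(nz)\partial_z+\Delta_{S^{n+1}}-2$. For $\eta=\frac1{n+1}$ the function $\cosh(\eta z)$ is a supersolution, since $\eta^2+n\eta<2$, and it dominates $|\chi|$ at infinity. By \eqref{cyl}, $\chi=O(\tanh nz)$ as $z\to0$. Hence $\chi=0$.

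\emph{Step 3.} Now $\zeta$ is independent of $z$, and by \eqref{tang} it is an infinitesimal Einstein deformation of the round sphere. It is therefore a Lie derivative \cite[Chapter 12]{Be}, along a vector field which we can make invariant by averaging. Thus $h=L_Yg_0$ over $\Oc$, and Lemma \ref{gauge} gives $h=0$.
\end{proof}

\subsection{The ultraspinning limit}

\begin{theorem}\label{unbounded}
$i(a)\to\infty$ as $a\to\infty$.
\end{theorem}

\begin{proof}
Use $\rho=a\sin\theta$ in place of $\theta$. As $a\to\infty$, on compact subsets of $\{r>1,\ \rho>0\}$, the coframe \eqref{frame} converges smoothly to $(\sqrt f\,dt,\ \rho\,d\varphi,\ dr/\sqrt f,\ d\rho)$, where $f=1-r^{1-k}$. Thus $g_a$ converges to the membrane of \cite{EM},
\begin{equation*}
g_\infty=-f\,dt^2+f^{-1}dr^2+r^2g_{S^k}+d\rho^2+\rho^2d\varphi^2 .
\end{equation*}
Moreover $d\mu\to r^k\rho\,dr\,d\rho$ and $\cot^2\theta/\Sigma\to\rho^{-2}$.

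For $u\in C_c^\infty(1,\infty)$ and $v\in C_c^\infty(0,\infty)$, consider the element of $\Hc_+$ given by
\begin{equation}\label{test}
h=u(r)v(\rho)\big(k\,\Pi-2r^2\cos^2\theta\,g_{S^k}\big),\qquad \Pi=-(e^0)^2+(e^r)^2 .
\end{equation}
For $g_\infty$ one has $|\nabla\Pi|^2=2kf/r^2$ and $\langle\mathring R\Pi,\Pi\rangle=-f''=k(k-1)r^{-1-k}$. The tensor in parentheses in \eqref{test} has square norm $2k(k+2)$. In the limit it differs from $(k+2)\Pi$ by a multiple of the Schwarzschild factor of $g_\infty$, which is parallel and annihilated by $\mathring R$. Therefore
\begin{equation}\label{limit}
\lim_{a\to\infty}\frac{\Q_a(h,h)}{2k(k+2)}=\mathfrak e(u)\int v^2\rho\,d\rho+\int u^2r^kdr\int(v')^2\rho\,d\rho ,
\end{equation}
where
\begin{equation*}
\mathfrak e(u)=\int_1^\infty\Big(f\,(u')^2+(k+2)\frac{1-kr^{1-k}}{r^2}\,u^2\Big)r^k\,dr .
\end{equation*}
This functional takes negative values, which reflects the negative mode of \cite{GPY}. Indeed,
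\begin{equation*}
\mathfrak e(r^{-k-2})=\frac{(k+2)(k+3)}{k+5}-(k+1)=\frac{1-k}{k+5}<0 .
\end{equation*}
Since $f$ vanishes linearly at $r=1$, a logarithmic cutoff there and an ordinary cutoff at infinity produce $u\in C_c^\infty(1,\infty)$ with $\mathfrak e(u)<0$. Fix this $u$.

Given $d\in\mathbb N$, take a $d$-dimensional subspace of $C_c^\infty(0,\infty)$ and dilate it until the right side of \eqref{limit} is negative definite on it. Let $\mathcal T_a\subset\Hc_+$ be the corresponding space of tensors \eqref{test}, normed by $v$. These tensors are supported in a fixed compact set $K\subset\{r>1,\ \rho>0\}$, and $\Q_a(h,h)\le-c\|v\|^2$ on $\mathcal T_a$ for large $a$.

It remains to estimate the interaction with $\Hc_-$. Multiples of $g_a$ do not interact with $h$. In the limit, both the metric and $h$ are invariant under $t\mapsto-t$, so the component $(L_ah)_{01}$ tends to zero uniformly on $K$. For a twist deformation $h'=\psi\,e^0\odot e^1$, this and \eqref{neg} give
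\begin{equation*}
2\Q_a(h,h')+\Q_a(h',h')\le o(1)\|v\|\,\|\psi\|_{L^2(K)}-c_K\|\psi\|^2_{L^2(K)}\le o(1)\|v\|^2 ,
\end{equation*}
with $c_K>0$ independent of large $a$. Thus $\mathcal S_a$ is negative definite on $\mathcal T_a$, and $i(a)\ge d$, for all large $a$.
\end{proof}

\section{Bifurcation}

We first reduce \eqref{eq} to finitely many dimensions. Let $a_*$ be degenerate and let $\mathcal K=\ker L_{a_*}$. By Proposition \ref{reduced}, $\mathcal K$ projects injectively to $\Hc_+$. Hence we can choose linear functionals $\pi_1,\dots,\pi_d$, independent of $a$, which restrict to a basis of $\mathcal K^*$ and have the form $\pi_i=(Z_i^a,\cdot)_a$. Here the $Z_i^a\in\Hc_+$ are smooth, compactly supported and analytic in $a$. The $\pi_i$ vanish on $\Hc_-$. Let $\mathcal Z\subset\Hc$ be their common kernel.

The map
\begin{equation*}
(\mathcal Z\cap S^{2,\alpha}_\nu)\times\R^d\to S^{0,\alpha}_{\nu+2},\qquad (z,\lambda)\mapsto\tfrac12\overline{L_{a_*}z}-\sum\lambda_iZ_i^{a_*},
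\end{equation*}
has index zero. It is injective: pairing with $\mathcal K$ gives $\lambda=0$, and then $z\in\mathcal K\cap\mathcal Z=0$. By the implicit function theorem there are analytic maps $z(a,e)\in\mathcal Z$ and $\lambda(a,e)$, defined near $(a_*,0)\in\R\times\mathcal K$, with
\begin{equation*}
\E_a\big(e+z(a,e)\big)=\sum\lambda_i(a,e)Z_i^a,\qquad z(a,0)=0,\qquad D_ez(a_*,0)=0 .
\end{equation*}
Put $J_a(e)=I_a(e+z(a,e))$. Then $DJ_a(e)=\sum\lambda_i(a,e)\pi_i$. So the critical points of $J_a$ give solutions of \eqref{eq}, and $e=0$ is always one of them. Let $B_a$ be the Hessian of $2J_a$ at $0$.

\begin{lemma}\label{jump}
For $a$ near $a_*$, the form $B_a$ is degenerate exactly when $a$ is, and $i(a)-\ind B_a$ is constant. The set of degenerate values is discrete.
\end{lemma}

\begin{proof}
Write $\mathcal Z=\mathcal Z_+\oplus\Hc_-$. Since $\mathcal Z_+$ is a complement of $\ker\mathcal S_{a_*}$ in $\Hc_+$, the form $\mathcal S_a|_{\mathcal Z_+}$ is non-degenerate, with constant index, for $a$ near $a_*$. The tensors $e+D_ez(a,0)e$, $e\in\mathcal K$, are $\Q_a$-orthogonal to $\mathcal Z$, and the restriction of $\Q_a$ to them is $B_a$. Their projections to $\Hc_+$ thus form the $\mathcal S_a$-orthogonal complement of $\mathcal Z_+$, and $\mathcal S_a\cong\mathcal S_a|_{\mathcal Z_+}\oplus B_a$. This proves the first statement.

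Since $\det B_a$ is analytic, each degenerate value is either isolated or interior to the degenerate set. The set of interior points is therefore open and closed in $\R$. It is empty by Proposition \ref{schw}.
\end{proof}

We use the following consequence of the homotopy invariance of critical groups \cite[Chapter 8]{MW}.

\medskip
\emph{Let $J_a$, $a\in[a_-,a_+]$, be a smooth family of functions near $0\in\R^d$ with $DJ_a(0)=0$. Suppose that the Hessians of $J_{a_-}$ and $J_{a_+}$ at $0$ are non-degenerate and have different indices. Then for some $a'\in[a_-,a_+]$ the point $(a',0)$ is a limit of points $(a,e)$ with $e\ne0$ and $DJ_a(e)=0$.}
\medskip

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{unbounded} and Lemma \ref{jump}, there are arbitrarily large isolated degenerate values across which $i(a)$ changes. Let $a_*>0$ be one of them with
\begin{equation}\label{large}
a_*^2>\frac{k+1}{k-1}.
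\end{equation}
Then $\ind B_a$ changes across $a_*$. Apply the quoted result on a small interval around $a_*$. By the inverse function theorem $a'$ must be degenerate, so $a'=a_*$. Thus $(a_*,0)$ lies in the closure of the semianalytic set $\{(a,e):e\ne0,\ DJ_a(e)=0\}$.

The curve selection lemma \cite{Lo} gives an analytic arc $(a(s),e(s))$ which starts at $(a_*,0)$ and lies in this set for $s>0$. By Theorem \ref{regular},
\begin{equation*}
g(s)=g_{a(s)}+h(s),\qquad h(s)=e(s)+z(a(s),e(s)),
\end{equation*}
is a regular black hole for small $s$. We must show that it is not Myers--Perry for small $s>0$.

Suppose that $g(s_l)$ is isometric to a Myers--Perry exterior for a sequence $s_l\to0$, $s_l>0$. Write $a_l=a(s_l)$ and $\epsilon_l=|e(s_l)|$. Since $z(a(s),e(s))=o(|e(s)|)$, a subsequence of $h(s_l)/\epsilon_l$ converges in $S^{2,\alpha}_\nu$ to some $e_\infty\in\mathcal K\setminus\{0\}$.

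\emph{The parameters.} The mass and angular momenta are Komar integrals, which can be evaluated on the sphere $\{t=0,\ r=2\}$. So those of $g(s_l)$ converge to those of $g_{a_*}$. Because of the $O(k+1)$ symmetry, only the angular momentum in the $\varphi$-plane is nonzero. The Myers--Perry metric in question is therefore singly spinning, and is a rescaling $c_l^2g_{b_l}$ with $(c_l,b_l)\to(1,a_*)$.

Its Killing algebra is $\R\partial_t\oplus\R\partial_\varphi\oplus\mathfrak{so}(k+1)$. The isometry preserves the stationary Killing field, the horizon generator and the subalgebra $\mathfrak{so}(k+1)$, up to signs which we normalize. Hence the surface gravities and the angular velocities agree. By \eqref{kO}, the scale invariant ratio
\begin{equation*}
\frac\Omega\kappa=\frac{2a}{k+1+(k-1)a^2}
\end{equation*}
is strictly decreasing in the range \eqref{large}. By Theorem \ref{regular} we get $b_l=a_l$, and then $c_l=1$.

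\emph{The isometry.} It follows that the isometry induces a diffeomorphism $\Phi_l$ of $\Oc$ which pulls back the data $(\mathsf G,g_\Oc,\ell)$ of $g_{a_l}$ in \eqref{block} to those of $g(s_l)$. For an admissible metric $g$ define
\begin{equation*}
\Gamma_g=(\sqrt{-\det\mathsf G},\ \ell):\Oc\to(0,\infty)^2 .
\end{equation*}
Then $\Gamma_{g_a}=(\sqrt P\sin\theta,\ r\cos\theta)$. This map is a diffeomorphism, because $P'>0$ and $P$ increases from $0$ to $\infty$. Hence $\Phi_l=\Gamma_{g_{a_l}}^{-1}\circ\Gamma_{g(s_l)}$, and so
\begin{equation*}
\Phi_l=\mathrm{id}+\epsilon_lY+o(\epsilon_l)\quad\text{in }C^1_{loc}(\Oc)
\end{equation*}
for a smooth vector field $Y$ on $\Oc$. Dividing $h(s_l)=\Phi_l^*g_{a_l}-g_{a_l}$ by $\epsilon_l$ and passing to the limit gives $e_\infty=L_Yg_{a_*}$ over $\Oc$. By Lemma \ref{gauge}, $e_\infty=0$, a contradiction. After shortening and reparametrizing the arc, the theorem follows.
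\end{proof}

\begin{proof}[Proof of Theorem \ref{nonunique}]
For small $s>0$, the mass $M$ and the angular momentum $J$ of $g(s)$ are close to those of $g_{a_j}$. In particular $M>0$, and $|J|^{D-3}/M^{D-2}$ is large when $j$ is large. For $D\ge6$ the rescalings of the metrics \eqref{MP} realize every pair $(M,J)$ with $M>0$. The one with the charges of $g(s)$ is not isometric to $g(s)$, by Theorem \ref{main}.
\end{proof}

\section{Appendix}

\subsection{Proof of Lemma \ref{Psi}}

By \eqref{wick},
\begin{equation*}
\begin{split}
ie^0&=\sqrt{P/\Sigma}\,\Big(\frac{1-a\Omega\sin^2\theta}\kappa\,d\tau-ia\sin^2\theta\,d\phi\Big),\\
e^1&=\frac{\sin\theta}{\sqrt\Sigma}\Big(U\,d\phi-\frac{i\Omega}\kappa(r^2-1)\,d\tau\Big).
\end{split}
\end{equation*}
The ratio $P/F$ is positive and analytic up to $r=1$, where it equals $(1+a^2)\kappa/\kappa_0$. The off-diagonal part of $\Psi_a$ is a combination, with analytic coefficients, of $\partial_\tau\otimes\sin^2\theta\,d\phi$ and $\partial_\phi\otimes(r^2-1)d\tau$. These are analytic tensors on $\X$.

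The diagonal entries are $1$ on $T^*S^k$ and
\begin{equation*}
u_0=\sqrt{\frac P{\Sigma F}}\,(1-a\Omega\sin^2\theta)\frac{\kappa_0}\kappa,\quad u_r=\sqrt{\frac{\Sigma F}P},\quad u_1=\frac U{r\sqrt\Sigma},\quad u_\theta=\frac{\sqrt\Sigma}r .
\end{equation*}
They are positive analytic functions of $(a,r,\cos^2\theta)$. One has $u_0=u_r$ at $r=1$, $u_1=u_\theta$ at $\theta=0$, and $u_\theta=1$ at $\theta=\pi/2$. These are exactly the conditions for the diagonal part to extend analytically over the three sets of singular orbits. Finally, the determinant of the $(0,1)$ block is $\frac{\kappa_0}{\kappa r}\sqrt{P/F}\ne0$, so $\Psi_a$ is invertible.

\subsection{Proof of Lemma \ref{twist}}

For a metric of the form \eqref{block}, the Ricci endomorphism on the Killing plane is $-\frac12\dv\mathsf J$. Here $\mathsf J=\mathsf G^{-1}d\mathsf G$, and the divergence is taken entrywise with respect to $d\mu$. A twist deformation $h$ changes only $\mathsf G$, and it preserves $d\mu$ to first order. With $H=\mathsf G^{-1}h$, the variation of $\mathsf J$ is $dH+[\mathsf J,H]$, and $\beta h=\frac12\tr(\mathsf JH)$. By \eqref{ids} and integration by parts,
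\begin{equation}\label{app1}
\Q_a(h,h)=\int\Big(\tr\big(dH\cdot(dH+[\mathsf J,H])\big)+2|\beta h|^2\Big)d\mu .
\end{equation}

Now pass to the frame $e^A$. Put
\begin{equation*}
\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad \sigma_2=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad \sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\end{equation*}
By \eqref{pqA}, $M=N+\frac12A\sigma_1$, where $N=\frac12(\tr M)I-\frac12p\,\sigma_3+\frac12q\,\sigma_2$ is the self-adjoint part. After conjugation by $e$, the matrices $H$, $\mathsf J$ and $dH$ become $\psi\sigma_2$, $2N$ and $d\psi\,\sigma_2-\psi[M,\sigma_2]$. Since $[\sigma_1,\sigma_2]=2\sigma_3$ and $[\sigma_3,\sigma_2]=-2\sigma_1$, the two factors in \eqref{app1} become
\begin{equation*}
d\psi\,\sigma_2-\psi A\,\sigma_3\mp\psi p\,\sigma_1 .
\end{equation*}
Also $\beta h=\psi\tr(N\sigma_2)=-\psi q$. The integrand of \eqref{app1} is therefore
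\begin{equation*}
-2|d\psi|^2+2\psi^2\big(|A|^2-|p|^2+|q|^2\big),
\end{equation*}
as claimed.

\subsection{Proof of the identity \eqref{T}}

From \eqref{frame} we have $\Sigma\,d\varphi=a(dt-a\sin^2\theta\,d\varphi)+(U\,d\varphi-a\,dt)$. Differentiating the coefficients of $e^0$ and $e^1$ then gives
\begin{equation*}
\begin{aligned}
M^0_0&=d\log\sqrt{P/\Sigma}-\frac{2a^2\sin\theta\cos\theta}\Sigma\,d\theta,&\qquad M^0_1&=-\frac{2a\cos\theta\sqrt P}\Sigma\,d\theta,\\
M^1_1&=d\log\frac{\sin\theta}{\sqrt\Sigma}+\frac{2r}\Sigma\,dr,& M^1_0&=\frac{2ar\sin\theta}{\Sigma\sqrt P}\,dr .
\end{aligned}
\end{equation*}
Since $|dr|^2=P/\Sigma$ and $|d\theta|^2=1/\Sigma$, we obtain
\begin{equation}\label{app2}
\begin{split}
\Sigma|p|^2&=\cot^2\theta+\frac{P'^2}{4P}+\frac{4x^2-2rP'}\Sigma+\frac{4(r^2P+x^2\Theta)}{\Sigma^2},\\
\Sigma|q|^2&=\Sigma|A|^2=\frac{4(r^2\Theta+x^2P)}{\Sigma^2}.
\end{split}
\end{equation}

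Let $\mathcal D=\Sigma\,\Box$. For $a\ne0$ it acts on functions of $r$ and $x$ by
\begin{equation*}
\mathcal D=r^{-k}\partial_r(r^kP\,\partial_r)+x^{-k}\partial_x(x^k\Theta\,\partial_x),\qquad \Theta=a^2-x^2,
\end{equation*}
and the case $a=0$ of \eqref{T} follows by continuity. We compute
\begin{equation*}
\Sigma\,\mathcal D(\Sigma^{-1})=-\frac{2(k+1)(P+\Theta)+2rP'-4x^2}\Sigma+\frac{8(r^2P+x^2\Theta)}{\Sigma^2}.
\end{equation*}
Combine this with \eqref{app2}, and use $P-\Theta=\Sigma-m$. The result is
\begin{equation}\label{app3}
\Sigma W-\Sigma\,\mathcal D(\Sigma^{-1})=\cot^2\theta+\frac{P'^2}{4P}+2(k-2)\frac{P+\Theta}\Sigma+\frac{2(r^2-x^2)(\Sigma-m)}{\Sigma^2}.
\end{equation}

Write $\psi_0=\Phi(r)/\Sigma$ with $\Phi=\sqrt P/U$. Then
\begin{equation*}
\frac{\mathcal D\psi_0}{\psi_0}=\Sigma\,\mathcal D(\Sigma^{-1})+\frac{\mathcal D\Phi}\Phi-\frac{4rP\Phi'}{\Sigma\,\Phi}.
\end{equation*}
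We have $rP'=2r^2+(k-1)m$ and $P''+kP'/r=2(k+1)$. These give
\begin{align}
-\frac{\mathcal D\Phi}\Phi&=-\frac{P'^2}{4P}+k+1+m\Big(\frac{2(k-3)}U+\frac{8r^2}{U^2}\Big),\label{app4}\\
\frac{4rP\Phi'}{\Sigma\,\Phi}&=-\frac{4r^2}\Sigma+m\Big(\frac{2(k-1)}\Sigma+\frac{8r^2}{U\Sigma}\Big).\label{app5}
\end{align}
The left side of \eqref{T} is the sum of \eqref{app3}, \eqref{app4} and \eqref{app5}. Using
\begin{equation*}
\frac{2(r^2-x^2)-4r^2}\Sigma=-2,\qquad \frac2\Sigma-\frac{2(r^2-x^2)}{\Sigma^2}=\frac{4x^2}{\Sigma^2},
\end{equation*}
we see that this sum equals the right side of \eqref{T}.

\begin{thebibliography}{EHNOR}

\bibitem[AKW]{AKW} A. Adam, S. Kitchen and T. Wiseman, \emph{A numerical approach to finding general stationary vacuum black holes}, Class. Quantum Grav. 29 (2012), 165002.

\bibitem[AM]{AM} V. Agostiniani and L. Mazzieri, \emph{On the geometry of the level sets of bounded static potentials}, Comm. Math. Phys. 355 (2017), 261--301.

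\bibitem[An]{An} Z. An, \emph{Ellipticity of Bartnik boundary data for stationary vacuum spacetimes}, arXiv preprint (2018); Comm. Math. Phys. 375 (2020).

\bibitem[Ba]{Ba} R. Bartnik, \emph{The mass of an asymptotically flat manifold}, Comm. Pure Appl. Math. 39 (1986), 661--693.

\bibitem[Be]{Be} A. Besse, \emph{Einstein Manifolds}, Springer, 1987.

\bibitem[CS]{CS} O. Chodosh and Y. Shlapentokh-Rothman, \emph{Time-periodic Einstein--Klein--Gordon bifurcations of Kerr}, Comm. Math. Phys. 356 (2017), 1155--1250.

\bibitem[CC]{CC} P. Chru\'sciel and J. Costa, \emph{On uniqueness of stationary vacuum black holes}, Ast\'erisque 321 (2008), 195--265.

\bibitem[Co]{Co} S. Collingbourne, \emph{The Gregory--Laflamme instability of the Schwarzschild black string exterior}, J. Math. Phys. 62 (2021), 032502.

\bibitem[D1]{D1} \'O. Dias, P. Figueras, R. Monteiro, J. Santos and R. Emparan, \emph{Instability and new phases of higher-dimensional rotating black holes}, Phys. Rev. D 80 (2009), 111701.

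\bibitem[D2]{D2} \'O. Dias, P. Figueras, R. Monteiro and J. Santos, \emph{Ultraspinning instability of rotating black holes}, Phys. Rev. D 82 (2010), 104025.

\bibitem[DSW]{DSW} \'O. Dias, J. Santos and B. Way, \emph{Rings, ripples, and rotation: connecting black holes to black rings}, JHEP 07 (2014), 045.

\bibitem[EFM]{EFM} R. Emparan, P. Figueras and M. Mart\'inez, \emph{Bumpy black holes}, JHEP 12 (2014), 072.

\bibitem[EHNOR]{EHNOR} R. Emparan, T. Harmark, V. Niarchos, N. Obers and M. Rodr\'iguez, \emph{The phase structure of higher-dimensional black rings and black holes}, JHEP 10 (2007), 110.

\bibitem[EM]{EM} R. Emparan and R. Myers, \emph{Instability of ultra-spinning black holes}, JHEP 09 (2003), 025.

\bibitem[ER]{ER} R. Emparan and H. Reall, \emph{A rotating black ring solution in five dimensions}, Phys. Rev. Lett. 88 (2002), 101101.

\bibitem[FW]{FW} P. Figueras and T. Wiseman, \emph{On the existence of stationary Ricci solitons}, Class. Quantum Grav. 34 (2017), 145007.

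\bibitem[GIS]{GIS} G. Gibbons, D. Ida and T. Shiromizu, \emph{Uniqueness and non-uniqueness of static black holes in higher dimensions}, Phys. Rev. Lett. 89 (2002), 041101.

\bibitem[GL]{GL} R. Gregory and R. Laflamme, \emph{Black strings and $p$-branes are unstable}, Phys. Rev. Lett. 70 (1993), 2837--2840.

\bibitem[GPY]{GPY} D. Gross, M. Perry and L. Yaffe, \emph{Instability of flat space at finite temperature}, Phys. Rev. D 25 (1982), 330--355.

\bibitem[HY]{HY} S. Hollands and S. Yazadjiev, \emph{Uniqueness theorem for 5-dimensional black holes with two axial Killing fields}, Comm. Math. Phys. 283 (2008), 749--768.

\bibitem[HLZ]{HLZ} Y. Huang, J. Li and X.-P. Zhu, \emph{Nonexistence of multiple black holes in stationary analytic vacuum spacetimes}, arXiv:2611.03766.

\bibitem[Ko]{Ko} H. Kodama, \emph{Perturbative uniqueness of black holes near the static limit in all dimensions}, Prog. Theor. Phys. 112 (2004), 249--274.

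\bibitem[LM]{LM} R. Lockhart and R. McOwen, \emph{Elliptic differential operators on noncompact manifolds}, Ann. Scuola Norm. Sup. Pisa 12 (1985), 409--447.

\bibitem[Lo]{Lo} S. {\L}ojasiewicz, \emph{Ensembles semi-analytiques}, IHES lecture notes, 1965.

\bibitem[MW]{MW} J. Mawhin and M. Willem, \emph{Critical Point Theory and Hamiltonian Systems}, Springer, 1989.

\bibitem[MI]{MI} Y. Morisawa and D. Ida, \emph{A boundary value problem for five-dimensional stationary rotating black holes}, Phys. Rev. D 69 (2004), 124005.

\bibitem[Mo]{Mo} C. Morrey, \emph{On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations I}, Amer. J. Math. 80 (1958), 198--218.

\bibitem[MP]{MP} R. Myers and M. Perry, \emph{Black holes in higher dimensional space-times}, Ann. Physics 172 (1986), 304--347.

\bibitem[SW]{SW} J. Smoller and A. Wasserman, \emph{Bifurcation and symmetry-breaking}, Invent. Math. 100 (1990), 63--95.

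\bibitem[ST]{ST} R. Suzuki and K. Tanabe, \emph{Stationary black holes: large $D$ analysis}, JHEP 09 (2015), 193.

\end{thebibliography}
\end{document}
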